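\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{3mm}{3mm}\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\title{\bf Claw-free graphs are asymptotically chromatic-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is chromatic-choosable when its choice number equals its chromatic number. Gravier and Maffray conjectured in 1997 that all claw-free graphs have this property. For line graphs of multigraphs this is the list colouring conjecture, which Kahn proved asymptotically. We prove the conjecture of Gravier and Maffray asymptotically: every claw-free graph $G$ satisfies $ch(G)=(1+o(1))\chi(G)$. Consequently, forbidding one induced subgraph $H$ forces $ch(G)=(1+o(1))\chi(G)$ if and only if $H$ is an induced subgraph of the claw. For line graphs of multigraphs, the proof also gives a power saving in the error term of Kahn's theorem.
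\end{abstract}

\section{Introduction}

All graphs in this paper are finite, and multigraphs have no loops. A {\em list assignment} $L$ of a graph $G$ gives each vertex $v$ a set $L(v)$ of colours. An {\em $L$-colouring} is a proper colouring in which each vertex takes a colour from its own list. The {\em choice number} $ch(G)$ is the least $k$ such that an $L$-colouring exists whenever all lists have at least $k$ colours. These notions are due to Vizing \cite{Vizing} and to Erd\H{o}s, Rubin and Taylor \cite{ERT}. We write $\chi(G)$, $\chi_f(G)$ and $\alpha(G)$ for the chromatic number, fractional chromatic number and independence number of $G$.

Although $ch(G)\ge\chi(G)$ always holds, bipartite graphs already have unbounded choice number. It is a basic problem to find conditions under which $G$ is {\em chromatic-choosable}, that is, $ch(G)=\chi(G)$; see \cite{Survey} for a survey.

One such condition is that $G$ has few vertices. Ohba \cite{Ohba} conjectured that $|V(G)|\le 2\chi(G)+1$ suffices. Reed and Sudakov \cite{RS} obtained an asymptotic version, and Noel, Reed and Wu \cite{NRW} proved the conjecture. Zhu and Zhu \cite{ZZ} then found all complete $k$-partite graphs on $2k+2$ vertices that are not chromatic-choosable. They are $K_{4,2\star(k-1)}$ and $K_{3\star(k/2+1),1\star(k/2-1)}$ with $k$ even, where $s\star t$ stands for $t$ parts of size $s$.

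Both of these graphs contain an induced {\em claw} $K_{1,3}$. Gravier and Maffray \cite{GM97,GM98} conjectured that the same is true of every graph that fails to be chromatic-choosable, whatever its order.

\begin{conjecture}\label{conj}
Every claw-free graph is chromatic-choosable.
\end{conjecture}

Line graphs of multigraphs are claw-free, and for them Conjecture \ref{conj} is the list colouring conjecture. Conjecture \ref{conj} is known for line graphs of bipartite multigraphs \cite{Galvin}, for graphs with $\alpha(G)\le2$ \cite{GM98}, for powers of cycles \cite{PW}, and for claw-free perfect graphs with clique number at most $4$ \cite{GMP}. The analogous conjecture for total graphs was recently disproved \cite{Noel}.

Kahn proved that $ch(G)=(1+o(1))\chi(G)$ for line graphs of simple graphs \cite{Kahn96}, and later for line graphs of multigraphs \cite{Kahn00}. Molloy and Reed \cite{MR} sharpened the first result, and weighted versions were given in \cite{BDLP}. Much less is known for claw-free graphs in general. A vertex has at most two neighbours in each colour class, so greedy colouring gives $ch(G)\le2\chi(G)-1$. Chudnovsky and Seymour \cite{CS6} bounded $ch(G)$ by twice the clique number when $G$ is connected and $\alpha(G)\ge3$, apart from one exceptional family. We know of no earlier bound for all claw-free graphs with a leading constant smaller than $2$.

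Our main theorem gives the optimal constant.

\begin{theorem}\label{thm-main}
For every $\delta>0$ there is $k_0$ such that every claw-free graph $G$ with $\chi(G)\ge k_0$ satisfies $ch(G)\le(1+\delta)\chi(G)$.
\end{theorem}

The proof does not use Kahn's theorems. For line graphs of multigraphs it gives the following bound, which is, as far as we know, the first with a power saving for unrestricted edge multiplicities. The exponent has not been optimised.

\begin{theorem}\label{thm-line}
If $G$ is the line graph of a multigraph, then
$$ch(G)\le\chi(G)+O\big(\chi(G)^{59/60}\big).$$
\end{theorem}

Suppose that $ch(G)=(1+o(1))\chi(G)$ holds for the graphs with no induced copy of $H$. Since $ch(K_{3\star k})=\lceil(4k-1)/3\rceil$ \cite{Kierstead}, the graph $H$ is complete multipartite with parts of size at most $3$. Moreover, $H$ is a forest. Indeed, there are graphs of large girth and large chromatic number \cite{Erdos}, and adding a bipartite component of large girth and large minimum degree makes the choice number as large as we wish \cite{Alon}. This gives the following characterisation.

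\begin{corollary}
The graphs $G$ with no induced copy of $H$ satisfy $ch(G)=(1+o(1))\chi(G)$ as $\chi(G)\to\infty$ if and only if $H$ is an induced subgraph of $K_{1,3}$.
\end{corollary}

A graph is {\em quasi-line} if each neighbourhood is a union of two cliques. King and Reed \cite{KR}, extending a result for line graphs \cite{SS}, proved that every quasi-line graph satisfies
\begin{equation}\label{eq-KR}
\chi(G)\le\chi_f(G)+3\sqrt{\chi_f(G)}.
\end{equation}

\begin{corollary}
Quasi-line graphs satisfy $ch(G)=(1+o(1))\chi_f(G)$.
\end{corollary}

This corollary fails for claw-free graphs: the join of $t$ five-cycles has $\chi=3t$ and $\chi_f=5t/2$. So a proof of Theorem \ref{thm-main}, unlike that of Kahn's theorem, cannot rest on a fractional colouring alone.

We now sketch the proof. Let $G$ be $k$-colourable, with lists of size slightly more than $k$. We treat the colours one at a time, and give each to a random independent set. For this to work, the uncoloured graph should become easier to colour at the same rate as the lists shrink. This need not happen. For example, a random half of $K_{2\star k}$ still needs about $3k/4$ colours.

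To locate the difficulty, we cut the colour classes into short segments, and use Ramsey's theorem to collect the segments into homogeneous groups. As $G$ is claw-free, the adjacencies within a group are described by a disjoint union of directed paths and directed cycles. Along a path, vertices can be exchanged between segments. A cycle gives rigid independent sets, which we call {\em rings}. With a suitable probability we identify a ring into one vertex whose list is the intersection of its lists, the operation used in \cite{NRW,ZZ}. Otherwise we delete the common colours from its lists. Every remaining colour then misses a vertex of the ring, so for that colour the cycle opens into paths. The interaction between different pieces of $G$ is governed by a matching polytope. Finally, a local lemma for adaptive processes removes all dependence on $|V(G)|$.

Section 2 contains the local lemma. Section 3 fixes the notation and constructs the groups, and Section 4 describes the exchanges within a group. Section 5 generates random matchings by a local rule. Section 6 shows how to assign one colour, and Section 7 repeats this until few vertices remain. The colouring is completed in Section 8.

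\section{A local lemma for adaptive processes}

Let $\cC$ be a graph. Suppose that its vertices hold independent random variables, each taking finitely many values. A random quantity or event is {\em $r$-local at} a vertex $X$ if it is determined by the variables held within distance $r$ of $X$.

We consider processes with a bounded number of steps, each of which uses a fresh family of such variables. Their distributions, and the rule for using them, may depend on the whole history. The next lemma uses Shearer's polynomial \cite{Shearer,ScS}. The idea of fixing variables one at a time while keeping this polynomial positive appears in work of Harvey, Srivastava and Vondr\'ak \cite{HSV}.

\begin{lemma}\label{lem-local}
Assume that every ball of radius $2r$ in $\cC$ has at most $D$ vertices. Each vertex $X$ carries a number $\phi_X\ge0$, which is initially at most $1/(4D)$. Assume that, as long as all these numbers have stayed below $1$, the next step is defined and, given the history, the new value of each $\phi_X$ is $r$-local at $X$ and has expectation at most the old value. Then the process has a complete run in which all $\phi_X$ stay below $1$.
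\end{lemma}

\begin{proof}
Call two distinct vertices {\em close} if their distance is at most $2r$, and let $C(X)$ be the set of vertices close to $X$. For $U\subseteq V(\cC)$ put
$$Z_U(\phi)=\sum_I(-1)^{|I|}\prod_{X\in I}\phi_X,$$
where $I$ ranges over the subsets of $U$ with no two close vertices. Write $Z=Z_{V(\cC)}$. For $X\notin U$,
\begin{equation}\label{eq-rec}
Z_{U\cup\{X\}}=Z_U-\phi_XZ_{U-C(X)}.
\end{equation}
Let $\cR$ be the set of non-negative vectors at which every $Z_U$ is positive. As $Z_{\{X\}}=1-\phi_X$, it suffices to keep $\phi$ in $\cR$.

Initially $Z_{U\cup\{X\}}\ge(1-\frac1{2D})Z_U>0$ whenever $X\notin U$. This follows from (\ref{eq-rec}) by induction on $|U|$, since the induction hypothesis gives $Z_U\ge(1-\frac1{2D})^DZ_{U-C(X)}\ge\frac12Z_{U-C(X)}$. So the initial vector lies in $\cR$.

We use the following fact.
\begin{quote}
$(*)$ If $\phi\in\cR$, if $\phi'\ge0$ differs from $\phi$ only on pairwise close vertices, and if $Z(\phi')>0$, then $\phi'\in\cR$.
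\end{quote}
Indeed, $Z$ is affine, and hence positive, on the line segment from $\phi$ to $\phi'$. At a first point of this segment outside $\cR$, all $Z_U$ would be non-negative and one of them zero. By (\ref{eq-rec}), $Z_U$ would there be non-increasing in $U$, giving $Z\le0$. This proves $(*)$.

Consider a step that starts with $\phi\in\cR$. First lower the coordinates, one at a time, to the expectations of their new values. By (\ref{eq-rec}) this does not decrease $Z$, so we remain in $\cR$ by $(*)$. Then reveal the variables of the step one at a time, keeping track of the conditional expectations of the new values. One variable affects only the coordinates in a ball of radius $r$. These are pairwise close, so $Z$ is affine in them, and its expectation is unchanged. Hence some outcome keeps $Z$ positive, and by $(*)$ this outcome keeps the vector in $\cR$. When all variables have been revealed, the vector consists of the new values.
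\end{proof}

\section{Notation and the structure of colour classes}

\begin{definition}
A {\em layout} of $G$ consists of a partition of $V(G)$ into {\em parts}, a partition of each part $P$ into {\em layers} $P_0,P_1,\ldots$, and a family of cliques called {\em hubs}, such that:
\begin{enumerate}
\item every edge between different parts has both ends in a common hub;
\item every edge within a part lies in one layer or joins consecutive layers, and every layer has independence number at most $3$;
\item every part $P$ meets at most two hubs, and meets them only in $P_0$.
\end{enumerate}
\end{definition}

The line graph of a multigraph $H$ has a layout in which the parts are single vertices, and each vertex of $H$ gives a hub formed by its incident edges.

For general claw-free graphs we use a theorem of Faenza, Oriolo and Stauffer, which is a coarser form of the structure theorem of Chudnovsky and Seymour \cite{CS5}. A {\em strip} is a graph with one or two designated cliques, its {\em extremities}. A {\em composition} of disjoint strips is obtained by partitioning the family of all extremities into classes and making the union of each class a clique. A strip is {\em distance simplicial} if it is connected and, for each extremity $A$ and each $j$, the vertices at distance $j$ from $A$ in the strip form a clique. A {\em net} is a triangle with a pendant vertex attached to each of its vertices.

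\begin{theorem}[\cite{FOS}]\label{thm-FOS}
Let $G$ be a connected claw-free graph. Then $\alpha(G)\le3$, or $G$ has no induced net, or $G$ is a composition of strips each of which is distance simplicial or has independence number at most $3$.
\end{theorem}

\begin{lemma}\label{lem-layout}
Every claw-free graph $G$ has a layout.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected. If $\alpha(G)\le3$, take one part, one layer and no hubs.

For a composition as in Theorem \ref{thm-FOS}, the strips are the parts and the unions of the classes are the hubs. A strip of independence number at most $3$ forms one layer. In any other strip $P$, let $P_j$ be the set of vertices at distance $j$ from the union of the extremities. It is covered by two cliques.

If $G$ has no induced net, take one part and no hubs, and let $P_j$ be the set of vertices at distance $j$ from a fixed vertex. These layers have independence number at most $2$ (see \cite{BD}); we include the argument. Let $j$ be least such that $P_j$ contains an independent set $\{x_1,x_2,x_3\}$. Then $j\ge2$. Choose a neighbour $y_i\in P_{j-1}$ of $x_i$. As $y_i$ has a neighbour in $P_{j-2}$, it is adjacent to only one of $x_1,x_2,x_3$. By the choice of $j$ we may assume that $y_1y_2$ is an edge. Let $g\in P_{j-2}$ be adjacent to $y_1$. Then $g$ is adjacent to $y_2$, as there is no claw at $y_1$. If $j\ge3$, then $g,y_1,y_2,x_1,x_2$ and a neighbour of $g$ in $P_{j-3}$ induce a net. So $j=2$, and $g$ is adjacent to $y_3$. According as $y_3$ has no, one or two neighbours in $\{y_1,y_2\}$, we find a net with triangle $gy_1y_2$, a claw, or a net with triangle $y_1y_2y_3$.
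\end{proof}

From now on $W$ is an integer larger than a suitable absolute constant, and
$$\eps=1/W,\quad \gamma=\eps^4,\quad a=6W,\quad b=54W^7,\quad m=W^2a(a+1)2^ab.$$
All constants implicit in $O(\cdot)$ are absolute. We fix a claw-free graph $G$ with a layout, and a square $k=q^2\ge\max\{\chi(G),W^{15}\}$. We also fix a partition of $V(G)$ into independent sets $S_i$, possibly empty, indexed by the pairs $i=(i_0,i_1)\in[q]^2$.

Hubs and layers are called {\em cells}; a hub and a layer count as different cells even if they are equal as sets. The {\em cell graph} $\cC$ joins consecutive layers of each part $P$, and joins $P_0$ to the hubs that meet $P$. Locality will always refer to $\cC$. For a vertex $v\in P_j$, let $\cN(v)$ consist of the hubs containing $v$ and those of the layers $P_{j-1},P_j,P_{j+1}$ that exist. The following facts are immediate.

\begin{observation}\label{obs-cells}
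Every cell has independence number at most $3$ and has at most $3k$ vertices. Every hub has at most $k$ vertices, and $\cC$ has maximum degree at most $k$. Every vertex $v$ lies in at most three cells, $|\cN(v)|\le4$, and the cells in $\cN(v)$ cover all neighbours of $v$.
\end{observation}

We now cut the sets $S_i$ into short pieces. Put $s_0(i)=-1$, and for $t\ge1$ put
$$s_t(i)=(t-1)W+1+(i_{t\bmod2}\bmod W).$$
Thus $(t-1)W<s_t(i)\le tW$. For a part $P$ and $t\ge0$, the set
$$T(P,t,i)=S_i\cap\bigcup_{s_t(i)<j<s_{t+1}(i)}P_j$$
is a {\em segment} of $P$, with {\em level} $t$, {\em index} $i$ and {\em boundaries} $s_t(i),s_{t+1}(i)$. The segments of one level lie within $2W$ consecutive layers, so each has at most $a$ vertices. Each layer meets segments of at most two levels. Only segments of level $0$ meet hubs.

\begin{definition}
A {\em group} is a sequence of $m$ distinct non-empty segments with the same part, level, boundaries and size, written as $T_j=\{v_{j,1},\ldots,v_{j,a'}\}$ for $j\in[m]$, such that:
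\begin{itemize}
\item[(G1)] the set of cells containing $v_{j,p}$ depends only on $p$;
\item[(G2)] for $j<j'$, whether $v_{j,p}$ and $v_{j',p'}$ are adjacent depends only on $(p,p')$.
\end{itemize}
The numbers $p\in[a']$ are the {\em positions} of the group.
\end{definition}

Fix a maximal family of disjoint groups. From now on, a group means a member of this family. Let $R\ge1$ be a number such that, for each part and level, at most $R$ vertices lie in segments that belong to no group.

\begin{lemma}\label{lem-ramsey}
One can take $R=2^{2^{O(W^2)}}$, independently of $G$ and $k$. If all parts are single vertices, one can take $R=1$.
\end{lemma}

\begin{proof}
Fix a part and a level, and number the vertices of each non-empty segment outside the groups. Label such a segment by its boundaries, its size, and the cells containing each of its numbered vertices. There are at most $W^2a(8W)^a$ labels. Order the segments with a given label, and colour each pair of them by the adjacency matrix between the earlier and the later one. This uses at most $n=2^{a^2}$ colours. By Ramsey's theorem, among any $n^{nm}$ of these segments there are $m$ that satisfy (G2). By maximality, each label occurs fewer than $n^{nm}$ times. This proves the first assertion, and the second is trivial.
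\end{proof}

Theorems \ref{thm-main} and \ref{thm-line} will both follow from the next statement.

\begin{theorem}\label{thm-tech}
If $k\ge RW^{15}$, then $ch(G)\le\lceil(1+35\eps^{1/4})k\rceil$.
\end{theorem}

We assume $k\ge RW^{15}$ until this theorem is proved. A vertex that belongs to no group is {\em loose} if it lies in a hub, and is {\em set aside} otherwise.

\begin{observation}\label{obs-aside}
Each part has at most $R$ loose vertices. In each cell, at most $7\eps k$ vertices are set aside.
\end{observation}

\begin{proof}
Loose vertices lie in segments of level $0$, which gives the first assertion. No vertex of a hub is set aside. For a layer $P_j$, at most $q\lceil q/W\rceil\le2\eps k$ indices $i$ have $j$ among their boundaries. So at most $6\eps k$ vertices of $P_j$ lie in no segment. At most $2R\le\eps k$ others lie in segments outside the groups.
\end{proof}

\section{Rings, slots and frames}

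In Sections 4--7, $L$ is a list assignment of $G$ in which every list has exactly $k$ colours.

For distinct positions $p,p'$ of a group, write $p\to p'$ if $v_{j,p}$ is adjacent to $v_{j',p'}$ whenever $j<j'$.

\begin{lemma}\label{lem-digraph}
This digraph is a disjoint union of directed paths and directed cycles, where cycles of length $2$ are allowed.
\end{lemma}

\begin{proof}
By (G2), the vertices $v_{1,p},\ldots,v_{m,p}$ form a clique or an independent set. By (G1) they lie in one layer, so they form a clique. If $p$ had two out-neighbours $p',p''$, then $v_{1,p}$ would be the centre of a claw with leaves $v_{2,p},v_{2,p'},v_{2,p''}$. Two in-neighbours would similarly give a claw with centre $v_{2,p}$.
\end{proof}

\begin{definition}
For each directed cycle $C$ of a group and each $j\in[m]$, the independent set $\{v_{j,p}:p\in C\}$ is a {\em ring}. A {\em unit} is a ring, or a single vertex that is not set aside. The {\em reduced list} $L^*$ is defined by
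$$L^*(O)=\bigcap_{v\in O}L(v),\qquad L^*(v)=L(v)-L^*(O)\quad(v\in O)$$
for each ring $O$, and by $L^*(v)=L(v)$ for all other units. A {\em $c$-unit} is a unit $u$ with $c\in L^*(u)$.
\end{definition}

Thus a ring and its vertices are all units. For a fixed colour $c$, however, the $c$-units are disjoint. Let $\cU(X)$ be the set of units that meet a cell $X$. As the rings are disjoint,
\begin{equation}\label{eq-units}
|\cU(X)|\le6k\qquad\text{and}\qquad\sum_{u\in\cU(X)}|L^*(u)|\le3k^2.
\end{equation}

\begin{lemma}\label{lem-frames}
For each group and each colour $c$, there are disjoint sets of $c$-units of the group, called {\em $c$-slots}, and a partition of these slots into at most $m/b$ families, called {\em frames}, such that:
\begin{itemize}
\item[(1)] each slot consists of $b$ units, all of which meet the same cells;
\item[(2)] no edge of $G$ joins units in different slots of the same frame;
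\item[(3)] at most $\eps^2m$ of the $c$-units of the group lie in no $c$-slot.
\end{itemize}
\end{lemma}

\begin{proof}
The {\em pattern} of $j\in[m]$ is the set $\{p:c\in L(v_{j,p})\}$. Fix a non-empty set $J$ of positions. Its {\em shapes} are the directed cycles contained in $J$, and the single positions of $J$ that lie on no such cycle. If $j$ has pattern $J$, then the $c$-units in $T_j$ are exactly the sets $u_{j,\pi}=\{v_{j,p}:p\in\pi\}$, where $\pi$ is a shape.

By Lemma \ref{lem-digraph}, the single positions induce a disjoint union of directed paths. For such a position $p$, let $h(p)$ be the number of arcs from $p$ to the end of its path. For a cycle $\pi$ put $h(\pi)=0$. Then $0\le h<a$, and every arc between different shapes decreases $h$.

List the elements of $[m]$ with pattern $J$ in increasing order. Cut this list into consecutive blocks $I_1,\ldots,I_d$ of size $b$, leaving fewer than $b$ elements. For each $f$ with $1\le f\le d-a$, form a frame whose slots are
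$$\{u_{j,\pi}:j\in I_{f+h(\pi)}\},\qquad \pi\text{ a shape of }J.$$
Over all $J$ this gives at most $m/b$ frames, and (1) follows from (G1).

Suppose that $v_{j,p}$ and $v_{j',p'}$ are adjacent and belong to different slots of one frame. Then $p\ne p'$ and $j\ne j'$, say $j<j'$. So $p\to p'$. This arc decreases $h$, and hence $j$ lies in a later block than $j'$, a contradiction. This proves (2).

For each pattern and shape, fewer than $(a+1)b$ units are left out. The total is at most $2^aa(a+1)b=\eps^2m$.
\end{proof}

We fix these slots and frames. Slots for different colours are regarded as distinct.

\section{Locally generated matchings}

Edmonds' theorem \cite{Edmonds} states that a non-negative weighting of the edges of a multigraph is a convex combination of matchings if and only if the weight at each vertex is at most $1$ and the weight inside each set of odd size $s\ge3$ is at most $(s-1)/2$. We combine it with the merging of matchings along short alternating paths, an idea of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}.

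\begin{lemma}\label{lem-matching}
Let $H$ be a multigraph on the set of cells, each of whose edges joins cells at distance at most $2$ in $\cC$. Let its edges have weights $w(e)\ge1/(2k)$. Assume that
\begin{itemize}
\item[(1)] the total weight at each cell is at most $1+\gamma$;
\item[(2)] there is a random matching $M_0$ of the complete graph on the cells such that the total weight between any two cells $X,X'$ is at most $\Pr(XX'\in M_0)+\gamma$.
\end{itemize}
Then there is a random matching $M$ of $H$ such that each event $e\in M$ has probability $(1-5\eps)w(e)$ and is $O(W\ln^3k)$-local at the ends of $e$.
\end{lemma}

\begin{proof}
Put $x=(1-2\eps)w$. The $x$-weight at each cell is at most $1-\eps$. Consider a set of cells of odd size $s\ge3$. If $s\ge W$, the $x$-weight inside it is at most $(1-\eps)s/2\le(s-1)/2$. If $s<W$, then by (2) this weight is at most
$$(1-2\eps)\Big(\frac{s-1}2+\gamma\binom s2\Big)\le\frac{s-1}2.$$
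So $x$ is a convex combination of matchings.

Let $N=2^n$ be the least power of $2$ with $N\ge k^2$. Replace each edge $e$ by $\lfloor(1-\eps)Nx(e)\rfloor\ge(1-2\eps)Nx(e)$ parallel copies. The line graph of the resulting multigraph has fractional chromatic number at most $(1-\eps)N$. By (\ref{eq-KR}), its chromatic number is at most $(1-\eps)N+3\sqrt N\le N$. Thus there are $N$ matchings of $H$ such that each $e$ lies in at least $(1-2\eps)Nx(e)$ of them.

Put $\eta=\eps/(2n)$ and $\ell=\lceil\eta^{-1}\ln(2/\eta)\rceil$. We {\em merge} two matchings $M',M''$ as follows. Keep their common edges. Their symmetric difference consists of paths and even cycles. Delete each of its edges independently with probability $\eta$, and then delete every remaining component with more than $2\ell$ edges. In each surviving component keep the edges of $M'$ or those of $M''$, according to a fair coin held by the first cell of the component in a fixed order. The result is a matching.

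If an edge is deleted with a long component, then the next $\ell$ edges in one of the two directions survived the first deletion. So each edge is deleted with probability at most $\eta+2(1-\eta)^\ell\le2\eta$. Hence an edge that lies in $g$ of the two matchings is kept with probability at least $(1-2\eta)g/2$.

Merge the $N$ matchings along a complete binary tree of depth $n$, using fresh coins each time. An edge $e$ belongs to the result with probability at least
$$(1-2\eta)^n(1-2\eps)x(e)\ge(1-5\eps)w(e).$$
A final independent deletion of edges makes the probability exactly $(1-5\eps)w(e)$. Let the coins of each edge be held by one of its ends. The outcome of one merge at $e$ depends only on the inputs and coins within distance $O(\ell)$. So the final outcome depends only on coins within distance $O(n\ell)=O(W\ln^3k)$.
\end{proof}

\section{Assigning one colour}

For a colour $c$ and hubs $K,K'$, possibly equal, let $A(c,K,K')$ be the set of loose vertices $v\in K\cap K'$ with $c\in L(v)$.

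\begin{definition}
A weighting $(z_u)$ of the units is {\em admissible} if $0\le z_u\le W/k$ for every unit, each loose vertex has weight $0$ or at least $1/(2k)$, and
\begin{equation}\label{eq-adm}
\sum_{v\in A}z_v\le\frac{|A|}k+\gamma\qquad\text{for every set }A=A(c,K,K').
\end{equation}
The {\em load} of a slot $Q$ is $Y_Q=\frac kb\sum_{u\in Q}z_u$. The slot is {\em overloaded} if $Y_Q>1$.
\end{definition}

\begin{lemma}\label{lem-one}
There is an integer $r$ with $2W<r=O(W\ln^3k)$ for which the following holds. For every admissible weighting and every colour $c$, there is a random set of $c$-units whose union is independent, such that the probability $y_u$ that a $c$-unit $u$ is chosen satisfies
\begin{itemize}
\item[(1)] $y_u\le z_u$;
\item[(2)] $y_u\ge(1-6\eps)z_u$, unless $u$ lies in an overloaded $c$-slot.
\end{itemize}
Moreover, the event that $u$ is chosen is $r$-local at every cell that $u$ meets.
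\end{lemma}

\begin{proof}
We first {\em invite} some groups and loose vertices, with no edges between any two of them. We then choose units within the invited groups. Put $\theta=1-5\eps$.

\medskip\noindent{\bf Step 1: Groups and vertices that meet hubs.}
Let $B$ be a subset of a part $P$ that meets a hub. The {\em link} of $B$ is the pair of cells $KK'$ if $B$ meets two hubs $K,K'$, and is the pair $KP_0$ if it meets only the hub $K$. All links arising from $P$ lie within a set of at most three cells, so any two of them intersect.

Call a group {\em attached} if it meets a hub. By (G1), it has the same link as each of its segments. Form a multigraph $H$ with an edge of weight $m/k$ for each attached group, and an edge of weight $z_v$ for each loose vertex $v$ with $c\in L(v)$ and $z_v>0$. Each edge joins the two cells of the corresponding link. By Observation \ref{obs-aside}, the loose vertices of one part have total weight at most $RW/k\le\gamma$.

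We check the hypotheses of Lemma \ref{lem-matching}. A group that meets a hub $K$ has exactly $m$ vertices in $K$. So by (\ref{eq-adm}) the weight at $K$ is at most $|K|/k+\gamma\le1+\gamma$. A part $P$ has at most $k$ segments of level $0$, so the weight at $P_0$ is also at most $1+\gamma$.

For each index $i$, the links of those segments $T(P,0,i)$ that meet hubs form a matching, since $S_i$ has at most one vertex in each hub. Let $M_0$ be this matching for a uniformly random $i$. Then $k\Pr(XX'\in M_0)$ is the number of segments with link $XX'$. In $H$, the groups contribute $1/k$ for each of their segments. On a pair $KP_0$, loose vertices add at most $\gamma$. On a pair $KK'$, they add at most $|A(c,K,K')|/k+\gamma$, and the vertices of $A(c,K,K')$ lie in distinct segments outside the groups, all with link $KK'$. So both hypotheses hold.

Let $M$ be the random matching given by Lemma \ref{lem-matching}. Invite the groups and loose vertices whose edges lie in $M$. At most one of them is invited in each part.

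\medskip\noindent{\bf Step 2: The other groups.}
Fix a part $P$, and let $I$ be the set of indices of the segments in its attached groups. Let $\mathcal A$ be the event that no attached group of $P$ is invited. Then $\Pr(\mathcal A)=1-\theta|I|/k\ge5\eps$.

Using fresh randomness, choose an index $\iota_0$ as follows. If an attached group of $P$ is invited, choose uniformly among the indices of its segments. If $\mathcal A$ occurs, choose each $i\in I$ with probability $(1-\theta)/(k\Pr(\mathcal A))$, and each $i\notin I$ with probability $1/(k\Pr(\mathcal A))$. These probabilities sum to $1$. The index $\iota_0$ is uniform on $[q]^2$, and given $\mathcal A$ it is independent of $M$.

Write $\iota_0=(\xi_0,\xi_1)$, and choose $\xi_2,\xi_3,\ldots$ independently and uniformly in $[q]$, as many as the levels of $P$ require. Put $\iota_t=(\xi_t,\xi_{t+1})$ for even $t$, and $\iota_t=(\xi_{t+1},\xi_t)$ for odd $t$. Every $\iota_t$ is uniform, and
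\begin{equation}\label{eq-bound}
s_{t+1}(\iota_t)=s_{t+1}(\iota_{t+1}).
\end{equation}
Invite an unattached group of level $t$ in $P$ if it contains the segment $T(P,t,\iota_t)$, unless $t=0$ and a loose vertex of $P$ has been invited. For $t\ge1$ the group is invited with probability $m/k$. For $t=0$, the event that it contains $T(P,0,\iota_0)$ implies $\mathcal A$, and given $\mathcal A$ a loose vertex of $P$ is invited with probability at most $\gamma/(5\eps)\le\eps$. Thus every group, attached or not, is invited with probability between $\theta m/k$ and $m/k$.

Counting loose vertices as having level $0$, at most one object is invited at each level of each part. By (\ref{eq-bound}), invited objects of different levels in a part are separated by a layer. Invited objects in different parts meet no common hub, as $M$ is a matching. So no edge of $G$ joins two invited objects.

\medskip\noindent{\bf Step 3: Choosing units.}
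Choose every invited loose vertex. Each invited group takes at most one of the following options. It takes each of its frames for $c$ with probability $(1-\eps)b/m$, and each of its $c$-units $u$ outside the $c$-slots with probability $(1-\eps)kz_u/m$. By Lemma \ref{lem-frames}, these probabilities sum to at most $(1-\eps)(1+\eps^2W)\le1$. If it takes a unit, that unit is chosen. If it takes a frame, then each slot $Q$ of the frame that is not overloaded chooses at most one unit, namely $u\in Q$ with probability $kz_u/b$. This is possible because $Y_Q\le1$.

By Lemma \ref{lem-frames}(2), the union of the chosen units is independent. Given that its group is invited, a $c$-unit $u$ is chosen with probability $(1-\eps)kz_u/m$, unless it lies in an overloaded $c$-slot, in which case it is not chosen. This proves (1) and (2).

Finally, let the variables used for $\iota_0$ be held by $P_0$. For $t\ge2$, let $\xi_t$ be held by $P_{(t-1)W}$, or by the last layer of $P$ if there is no such layer. Let the variables of a group be held by a layer that it meets. Then Steps 2 and 3 increase the radius of dependence by only $O(W)$.
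\end{proof}

\section{Colouring almost all vertices of every cell}

This section proves the following lemma.

\begin{lemma}\label{lem-partial}
There is an $L$-colouring of an induced subgraph of $G$ that leaves at most $202\eps k$ vertices of each cell uncoloured.
\end{lemma}

As in Johansson's method (see \cite{MRbook}), we maintain weights whose expectations do not change. Put $k'=(1+2\eps)k$. Initially $z_u=1/k'$ for every unit $u$. A unit is {\em active} while $z_u>0$.

The process first makes one step for each ring $O$. Put $n_O=|L^*(O)|+\eps k$. With probability $n_O/k'$, set $z_O=1/n_O$ and set $z_v=0$ for all $v\in O$. Otherwise set $z_O=0$ and set
$$z_v=\frac1{k'-n_O}=\frac1{|L^*(v)|+\eps k}\qquad\text{for all }v\in O.$$
The coin is held by a layer that meets $O$. After these steps, the active units partition the vertices that are not set aside, and each active unit satisfies
\begin{equation}\label{eq-start}
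|L^*(u)|+\eps k\le 1/z_u\le|L^*(u)|+2\eps k.
\end{equation}

The process then makes one step for each colour $c$, in a fixed order. The step is defined if the current weighting is admissible. Apply Lemma \ref{lem-one}, give the colour $c$ to all vertices of the chosen units, and set the weights of these units to $0$. For every other $c$-unit, replace $z_u$ by $z_u/(1-y_u)$. The coloured vertices always form an $L$-coloured induced subgraph.

If an active $c$-unit is not chosen, then
\begin{equation}\label{eq-drop}
1/z_u\ \text{ decreases by }\ y_u/z_u\in[0,1].
\end{equation}
With (\ref{eq-start}), this shows that $z_u\le W/k$ at all times. The weight of an active loose vertex never falls below $1/k'$. So the only condition of admissibility that could fail is (\ref{eq-adm}).

We write $\Delta$ for the change in one step, and $\E$ for expectation given the history before that step. For a cell $X$, put $\delta_X=\sum_{u\in\cU(X)}|\Delta z_u|$.

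\begin{lemma}\label{lem-var}
In every step, $\E\Delta z_u=0$ and $\delta_X\le6W/k$. Along every run, the sum of $\E|\Delta z_u|$ over the steps is at most $3W^2/k$.
\end{lemma}

\begin{proof}
The first assertion follows from the rules for updating the weights. The step of a ring changes at most four weights in $\cU(X)$, namely those of the ring and of at most three of its vertices. Each changes by at most $W/k$.

In the step of a colour, at most three units of $\cU(X)$ are chosen. Hence the probabilities $y_u$ of the $c$-units in $\cU(X)$ also sum to at most $3$. A chosen unit loses at most $W/k$. Any other $c$-unit gains $y_u$ times its new weight, which is at most $y_uW/k$. So $\delta_X\le6W/k$.

A unit is affected by at most one ring step and at most $k$ colour steps. In a colour step $\E|\Delta z_u|=2y_uz_u\le2W^2/k^2$. The total is at most $W/k+2W^2/k\le3W^2/k$.
\end{proof}

For a $c$-slot $Q$, let $\bar Y_Q$ be equal to $Y_Q$ until the beginning of the step of $c$, and constant afterwards. The {\em tests} at a cell $X$ are the following quantities:
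\begin{itemize}
\item[(T1)] $\sum_{u\in\cU(X)}z_u$;
\item[(T2)] if $X$ is a hub, $\sum_{v\in A}z_v$ for each non-empty set $A=A(c,X,K')$;
\item[(T3)] $\Psi_X=\frac b{k^2}\sum_Q(\bar Y_Q-k/k')^2$, where $Q$ ranges over the slots of all colours that are contained in $\cU(X)$.
\end{itemize}
There are at most $2k^2+2\le3k^2$ tests at $X$. Every test $F$ at $X$ satisfies
\begin{equation}\label{eq-lip}
|\Delta F|\le2W\delta_X.
\end{equation}
For (T3), this holds because $0\le\bar Y_Q\le W$ and each unit lies in at most $k$ slots. Let $M_F$ be the sum of $\Delta F-\E\Delta F$ over the steps made so far.

\begin{lemma}\label{lem-run}
The process has a complete run in which $M_F<\gamma$ for every test $F$ at all times.
\end{lemma}

\begin{proof}
Let $F$ be a test at $X$, and let $V_F$ be the sum of the conditional variances of $\Delta F$ over the steps made so far. By (\ref{eq-units}), (\ref{eq-lip}) and Lemma \ref{lem-var}, we always have $|\Delta M_F|\le24W^2/k$ and
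$$V_F\le4W^2\cdot\frac{6W}k\sum\E\delta_X\le4W^2\cdot\frac{6W}k\cdot18W^2=\frac{432W^5}k=:\sigma^2.$$
Put $\lambda=\gamma/(2\sigma^2)$, so that $\lambda|\Delta M_F|\le1$, and define
$$\phi_X=\sum_{F\text{ a test at }X}\exp\big(\lambda(M_F-\gamma)+\lambda^2(\sigma^2-V_F)\big).$$
Since $e^x\le1+x+x^2$ for $|x|\le1$, the expected new value of $\phi_X$ is at most its old value. Given the history, the new value is determined by the new weights of the units in $\cU(X)$. So it is $r$-local at $X$.

If all $\phi_X$ are below $1$, then $M_F<\gamma$ for every test. For a test of type (T2), $M_F$ is the increase of $F$ from its initial value $|A|/k'$. Hence (\ref{eq-adm}) holds, and the next step is defined.

A ball of radius $2r$ in $\cC$ has at most $D=k^{2r+1}$ vertices, and $\ln D=O(W\ln^4k)$. As $k\ge W^{15}$ and $W$ is large, initially
$$\phi_X\le3k^2\exp\Big(-\frac{k}{1728W^{13}}\Big)\le3k^2\exp\Big(-\frac{Wk^{1/15}}{1728}\Big)\le\frac1{4D}.$$
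Lemma \ref{lem-local} now gives the required run.
\end{proof}

\noindent{\bf Proof of Lemma \ref{lem-partial}.}
Take the run given by Lemma \ref{lem-run}, and fix a cell $X$. By Lemma \ref{lem-frames}(1), each slot is contained in $\cU(X)$ or disjoint from it. By (\ref{eq-units}), at most $3k^2/b$ slots are contained in it.

For such a slot $Q$, Lemma \ref{lem-var} gives $\E\Delta\bar Y_Q=0$, $|\Delta\bar Y_Q|\le6W/b$, and $\sum\E|\Delta\bar Y_Q|\le3W^2$. Summing over all steps, we get
$$\sum\E\Delta\Psi_X=\frac b{k^2}\sum_Q\sum\E\big[(\Delta\bar Y_Q)^2\big]\le\frac b{k^2}\cdot\frac{3k^2}b\cdot\frac{18W^3}b=\gamma.$$
As $\Psi_X$ starts at $0$, its final value is at most $2\gamma$.

Call a slot {\em bad} if it was overloaded at the beginning of the step of its colour. A bad slot ends with $\bar Y_Q-k/k'\ge\eps$. So $\cU(X)$ contains at most $2\eps^2k^2/b$ bad slots. Consequently, at most $2\eps k$ units of $\cU(X)$ lie in more than $\eps k$ bad slots.

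Let $u$ be a unit that is active at the end and lies in at most $\eps k$ bad slots. By (\ref{eq-start}), (\ref{eq-drop}) and Lemma \ref{lem-one}(2), its final weight satisfies
$$1/z_u\le2\eps k+6\eps k+\eps k=9\eps k.$$
The test (T1) has final value at most $6+\gamma\le7$. So $\cU(X)$ contains at most $63\eps k$ such units.

In total, at most $65\eps k$ units of $\cU(X)$ are active at the end, and each has at most three vertices in $X$. Every uncoloured vertex lies in an active unit or is set aside. By Observation \ref{obs-aside}, at most $195\eps k+7\eps k$ vertices of $X$ are uncoloured.
\hfill\rule{3mm}{3mm}

\section{Completing the colouring}

The remaining vertices will use colours reserved in advance, as in \cite{MR}.

\medskip\noindent{\bf Proof of Theorem \ref{thm-tech}.}
Put $\rho=7\eps^{1/4}$. As $W$ is large, $\rho\le1/15$. Let $L$ be a list assignment with lists of size $\lceil(1+5\rho)k\rceil$. Independently for each cell and each colour, declare the cell {\em closed} for the colour with probability $\rho$. Put
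\begin{align*}
L_1(v)&=\{c\in L(v):\text{ no cell containing $v$ is closed for }c\},\\
L_2(v)&=\{c\in L(v):\text{ every cell in $\cN(v)$ is closed for }c\}.
\end{align*}
By Observation \ref{obs-cells}, $L_1(u)\cap L_2(v)=\emptyset$ for every edge $uv$.

The sizes of $L_1(v)$ and $L_2(v)$ are binomial variables. Their means are at least $(1-3\rho)(1+5\rho)k\ge(1+\rho)k$ and $\rho^4k=2401\eps k$, respectively. By Chernoff's inequality, the event that $|L_1(v)|<k$ or $|L_2(v)|<1200\eps k$ has probability at most $2e^{-\eps k}$. This event depends only on the cells in $\cN(v)$, and each cell belongs to $\cN(u)$ for at most $9k$ vertices $u$. So it is mutually independent of all but at most $36k$ of the other such events. By the Lov\'asz local lemma, we can choose the closed cells so that none of these events occurs.

Apply Lemma \ref{lem-partial} to $k$-element subsets of the lists $L_1(v)$. Afterwards every vertex has at most $4\cdot202\eps k=808\eps k$ uncoloured neighbours. So the uncoloured vertices can be coloured greedily from the lists $L_2(v)$. This creates no conflict with the vertices coloured earlier, and gives an $L$-colouring of $G$.
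\hfill\rule{3mm}{3mm}

\medskip\noindent{\bf Proof of Theorems \ref{thm-main} and \ref{thm-line}.}
Let $G$ be claw-free with $\chi(G)$ large, and put $k=\lceil\sqrt{\chi(G)}\,\rceil^2=\chi(G)+O(\sqrt{\chi(G)})$. By Lemma \ref{lem-layout}, $G$ has a layout. By Lemma \ref{lem-ramsey}, the condition $k\ge RW^{15}$ holds for some $W$ of order $\sqrt{\ln\ln k}$. Theorem \ref{thm-tech} gives
$$ch(G)\le\Big(1+O\big((\ln\ln\chi(G))^{-1/8}\big)\Big)\chi(G),$$
which proves Theorem \ref{thm-main}.

If $G$ is the line graph of a multigraph, use the layout whose parts are single vertices. Then $R=1$, and we can take $W=\lfloor k^{1/15}\rfloor$. Theorem \ref{thm-tech} gives $ch(G)\le k+O(k^{59/60})$, which proves Theorem \ref{thm-line}.
\hfill\rule{3mm}{3mm}

\medskip
Conjecture \ref{conj} in its exact form remains open. The gap between the error terms in our two theorems comes entirely from the construction of the groups. A natural next question is whether there is $c>0$ such that $ch(G)\le\chi(G)+O(\chi(G)^{1-c})$ for all claw-free graphs $G$.

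\begin{thebibliography}{99}

\bibitem{Alon} N. Alon. Degrees and choice numbers. Random Structures Algorithms, 16 (2000), 364--368.

\bibitem{BDLP} M. Bonamy, M. Delcourt, R. Lang and L. Postle. Edge-colouring graphs with local list sizes. arXiv:2007.14944.

\bibitem{BD} A. Brandst\"adt and F. F. Dragan. On linear and circular structure of (claw, net)-free graphs. Discrete Appl. Math., 129 (2003), 285--303.

\bibitem{CVZ} C. Chekuri, J. Vondr\'ak and R. Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. Proc. SODA 2011, 1080--1097.

\bibitem{CS5} M. Chudnovsky and P. Seymour. Claw-free graphs. V. Global structure. J. Combin. Theory Ser. B, 98 (2008), 1373--1410.

\bibitem{CS6} M. Chudnovsky and P. Seymour. Claw-free graphs. VI. Colouring. J. Combin. Theory Ser. B, 100 (2010), 560--572.

\bibitem{Edmonds} J. Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. J. Res. Nat. Bur. Standards Sect. B, 69B (1965), 125--130.

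\bibitem{Erdos} P. Erd\H{o}s. Graph theory and probability. Canad. J. Math., 11 (1959), 34--38.

\bibitem{ERT} P. Erd\H{o}s, A. L. Rubin and H. Taylor. Choosability in graphs. Congr. Numer., 26 (1980), 125--157.

\bibitem{FOS} Y. Faenza, G. Oriolo and G. Stauffer. Solving the weighted stable set problem in claw-free graphs via decomposition. J. ACM, 61 (2014), no. 4, Article 20.

\bibitem{Galvin} F. Galvin. The list chromatic index of a bipartite multigraph. J. Combin. Theory Ser. B, 63 (1995), 153--158.

\bibitem{GM97} S. Gravier and F. Maffray. Choice number of 3-colorable elementary graphs. Discrete Math., 165/166 (1997), 353--358.

\bibitem{GM98} S. Gravier and F. Maffray. Graphs whose choice number is equal to their chromatic number. J. Graph Theory, 27 (1998), 87--97.

\bibitem{GMP} S. Gravier, F. Maffray and L. Pastor. On the choosability of claw-free perfect graphs. Graphs Combin., 32 (2016), 2393--2413.

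\bibitem{HSV} N. J. A. Harvey, P. Srivastava and J. Vondr\'ak. Computing the independence polynomial: from the tree threshold down to the roots. Proc. SODA 2018, 1557--1576.

\bibitem{Kahn96} J. Kahn. Asymptotically good list-colorings. J. Combin. Theory Ser. A, 73 (1996), 1--59.

\bibitem{Kahn00} J. Kahn. Asymptotics of the list-chromatic index for multigraphs. Random Structures Algorithms, 17 (2000), 117--156.

\bibitem{Kierstead} H. A. Kierstead. On the choosability of complete multipartite graphs with part size three. Discrete Math., 211 (2000), 255--259.

\bibitem{KR} A. D. King and B. Reed. Asymptotics of the chromatic number for quasi-line graphs. J. Graph Theory, 73 (2013), 327--341.

\bibitem{MR} M. Molloy and B. Reed. Near-optimal list colorings. Random Structures Algorithms, 17 (2000), 376--402.

\bibitem{MRbook} M. Molloy and B. Reed. Graph Colouring and the Probabilistic Method. Springer, Berlin, 2002.

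\bibitem{Noel} J. A. Noel. The List Total Colouring Conjecture is false. arXiv:2609.38417.

\bibitem{NRW} J. A. Noel, B. A. Reed and H. Wu. A proof of a conjecture of Ohba. J. Graph Theory, 79 (2015), 86--102.

\bibitem{Ohba} K. Ohba. On chromatic-choosable graphs. J. Graph Theory, 40 (2002), 130--135.

\bibitem{PW} A. Prowse and D. R. Woodall. Choosability of powers of circuits. Graphs Combin., 19 (2003), 137--144.

\bibitem{RS} B. Reed and B. Sudakov. List colouring of graphs with at most $(2-o(1))\chi$ vertices. Proc. ICM (Beijing, 2002), Vol. III, 587--603.

\bibitem{SS} P. Sanders and D. Steurer. An asymptotic approximation scheme for multigraph edge coloring. ACM Trans. Algorithms, 4 (2008), no. 2, Article 21.

\bibitem{ScS} A. D. Scott and A. D. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. J. Stat. Phys., 118 (2005), 1151--1261.

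\bibitem{Shearer} J. B. Shearer. On a problem of Spencer. Combinatorica, 5 (1985), 241--245.

\bibitem{Survey} N. K. Vasudevan, K. Somasundaram and N. Narayanan. List-coloring and chromatic-choosability -- a dynamic survey. arXiv:2606.31702.

\bibitem{Vizing} V. G. Vizing. Coloring the vertices of a graph in prescribed colors. Diskret. Analiz, 29 (1976), 3--10.

\bibitem{ZZ} J. Zhu and X. Zhu. Minimum non-chromatic-choosable graphs with given chromatic number. arXiv:2201.02060.

\end{thebibliography}
\end{document}
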